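\documentclass[11pt,leqno]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\makeatletter
\renewcommand{\subsection}{\@startsection{subsection}{2}{\z@}{2ex}{-0.5em}{\normalfont\normalsize\bfseries}}
\makeatother
\numberwithin{equation}{subsection}

\newtheorem*{mainthm}{Main theorem}
\newtheorem*{thm*}{Theorem}
\newtheorem*{prop*}{Proposition}
\newtheorem*{lem*}{Lemma}
\newtheorem*{cor*}{Corollary}
\newtheorem*{conj*}{Conjecture}
\newtheorem*{cl}{Claim}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\HH}{\mathrm{H}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\End}{End}

\begin{document}
\title{A de Rham proof of Serre's conjecture on Artin characters\\ in equal characteristic}
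\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Serre attached an Artin character to a finite group acting on a regular local ring with an isolated fixed point, and conjectured that it comes from a representation over $\Q_\ell$.
Abe proved this for rings of characteristic $p$ by means of nearby cycles.
We give a short proof that uses only power series, residues and character theory.
\end{abstract}

\section*{Introduction}
Consider a finite group $G$ acting on a regular local ring $(A,\m)$ of dimension $d$.
For $\sigma\in G$, the differences $a-\sigma(a)$ generate an ideal $I_\sigma$, which defines the fixed scheme of $\sigma$.
We impose Serre's three hypotheses:
\begin{itemize}
\item $A^G$ is noetherian, and $A$ is a finite $A^G$-module;
\item $i(\sigma):=\mathrm{length}(A/I_\sigma)$ is finite whenever $\sigma\neq1$;
\item $A^G$ and $A$ have the same residue field.
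\end{itemize}
The \emph{Artin character} of the action is the class function given by
\[
 a_G(\sigma):=-i(\sigma)\quad(\sigma\neq1),\qquad a_G(1):=\sum_{\sigma\neq1}i(\sigma).
\]

\begin{conj*}[Serre {\cite[\S6]{S}}]
For every prime $\ell$ invertible in $A$:
\begin{enumerate}
\item some representation of $G$ over $\overline{\Q}_\ell$, the \emph{Artin representation}, has character $a_G$;
\item this representation can be realized over $\Q_\ell$.
\end{enumerate}
\end{conj*}

\noindent
Our purpose is to give a simpler proof of the following result.

\begin{mainthm}[Abe \cite{Abe}]
If $A$ contains a finite field, both parts of the conjecture hold.
\end{mainthm}

For $d=1$ the conjecture is a theorem of Artin and Serre.
For $d=2$, Kato, S.~Saito and T.~Saito \cite{KSS} settled equal characteristic, Abbes \cite{Abb} treated mixed characteristic under further hypotheses, and Kato and T.~Saito \cite{KS,KS2} obtained part 1 in general.

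Abe's proof, the only earlier one we know for arbitrary $d$, starts from a reduction in \cite[\S5]{KSS} to a trace formula for the vanishing cycles of an invariant function $f$ with an isolated critical point.
He twists by the Artin--Schreier sheaf of $ft'$ and lets the parameter $t'$ move from $0$ to $\infty$.
This requires the relative Lefschetz--Verdier pairing of Lu and Zheng \cite{LZ}, and an extension theorem for locally acyclic complexes based on Orgogozo's work \cite{O}.
Part 2 is then obtained by a comparison that uses Laumon's local Fourier transform \cite{L}.

Here is the plan of our proof.
We may take $A=k[[x_1,\dots,x_d]]$ with $k$ perfect.
We keep the invariant function $f$ of \cite{KSS} and Abe's idea of an exponential twist, but we use the actual exponential.
Lift $f$ to a power series $F$ over the Witt ring $W$ of $k$, and put
\[
 V:=e^F\Omega^d_{W[[x]]}\big/\dd\bigl(e^F\Omega^{d-1}_{W[[x]]}\bigr).
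\]
This is a free $W$-module of finite rank.
The action of $G$ need not lift to $W[[x]]$, but each element lifts, and by Taylor's formula all its lifts act on $V$ in the same way.
In \S\ref{sec1} we show that
\[
 \Tr(\sigma;V)=(-1)^d\,i(\sigma)\qquad(\sigma\neq1)
\]
by restricting the Cauchy kernel to the graph of a lift.
Part 1 follows at once.
In \S\ref{sec2} we observe that part 2 needs no more geometry, because the argument of \cite[\S19.2]{Slin} for $d=1$ applies in every dimension.

No \'etale cohomology is used, the action is never algebraized, and the case $d=1$ is not assumed.
Beyond basic commutative and homological algebra, we quote only Jacobson's formula for a $p$-th power, the facts on local cohomology in \ref{loc}, and the two facts on characters in \ref{facts}.
The construction also yields, in equal characteristic, the $p$-adic rationality conjectured in \cite[\S3.2]{Abe}, where a $p$-adic version of the nearby cycle argument is proposed; see \ref{padic}.

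The techniques have well-known sources.
The module $V$ is a local form of Dwork's cohomology \cite{D} and an analogue of the Brieskorn lattice.
Independence of the lift is the homotopy argument of Monsky and Washnitzer \cite{MW}.
The use of $p$-curvature to control a twisted de Rham complex is familiar from \cite{OV}; see \cite[\S9]{PS} for recent work on such complexes for isolated singularities in characteristic $p$.
The trace computation follows the classical proof of the Lefschetz formula by the class of the diagonal, whose version for matrix factorizations is in \cite{PV}.

\subsection*{Conventions}
\begin{itemize}
\item The ring $A$ has characteristic $p>0$, and $\ell\neq p$ is a prime.
The regular character of $G$ is $r_G$.
If $d=0$ then $a_G=r_G-1$, so we assume $d\geq1$.

\item We write $x=(x_1,\dots,x_d)$, $\partial_j=\partial/\partial x_j$ and $\dd x=\dd x_1\wedge\dots\wedge\dd x_d$, and similarly for other tuples.
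Differential forms on a power series ring are continuous and relative to the ring of coefficients.

\item The closed point of a local scheme is denoted by $o$.
Sheaves are Zariski sheaves, and $\HH^r_Z$ is (hyper)cohomology with supports in $Z$.
\end{itemize}

\section{Construction of the representation}
\label{sec1}

\subsection{}
\label{red}
By Cohen's theorem, the completion of the local ring $A^G$ has a coefficient field $k$.
Its image in $\widehat A$ is a coefficient field fixed pointwise by $G$.
Thus $\widehat A=k[[x]]$, and $G$ acts by substitutions.
By continuity, $I_\sigma\widehat A$ contains $a-\sigma(a)$ for all $a\in\widehat A$, so it is generated by the $x_j-\sigma(x_j)$.
Hence
\[
 i(\sigma)=\dim_k k[[x]]/\bigl(x_1-\sigma(x_1),\dots,x_d-\sigma(x_d)\bigr)\qquad(\sigma\neq1).
\]
We may therefore assume that $A=k[[x]]$, and we are free to enlarge $k$.

\begin{lem*}
There are invariant elements $f_1,\dots,f_m\in\m$ with the following property.
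If $c=(c_1,\dots,c_m)$ are indeterminates and $f=\sum c_rf_r$, then the ideal $(\partial_1f,\dots,\partial_df)$ has finite colength in $k(c)[[x]]$.
\end{lem*}
\begin{proof}
With indeterminates $t_1,\dots,t_d,T$, put $a=\sum t_jx_j$ and $P(T)=\prod_{\sigma\in G}(T-\sigma(a))$.
Let the $f_r$ be the coefficients of $P(T)-T^{|G|}$ as a polynomial in $t,T$.
We first show that the matrix $(\partial_jf_r)$ has rank $d$ at every prime $\mathfrak p\neq\m$ of $A$.
Suppose that a derivation $\sum v_j\partial_j\colon A\to\kappa(\mathfrak p)$ kills all the $f_r$.
Applying it to the equation $P(a)=0$ gives
\[
 \Bigl(\sum t_jv_j\Bigr)\prod_{\sigma\neq1}(a-\sigma(a))=0\quad\text{in }\kappa(\mathfrak p)[t].
\]
No factor $a-\sigma(a)$ vanishes there, because $I_\sigma\not\subset\mathfrak p$.
So all $v_j$ are zero, as required.

It follows that over $\Spec A\setminus\{o\}$ the equations $\partial_jf=0$ define a vector subbundle of corank $d$ in $\Spec A[c]$.
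A prime of $A[c]$ that contains the $\partial_jf$ but not $\m$ therefore has height at least $d$.
It cannot lie inside the prime $\m A[c]$, whose height is $d$.
So the ideal $(\partial_1f,\dots,\partial_df)$ contains a power of $\m$ in $A[c]_{\m A[c]}$, and hence also in $k(c)[[x]]$.
\end{proof}

After replacing $k$ by an algebraic closure of $k(c)$, we are in the following situation, which we keep throughout \S\ref{sec1}:
\begin{equation}
\label{hyp}
 k\text{ is perfect},\qquad f\in\m\text{ is invariant},\qquad \dim_kA/(\partial_1f,\dots,\partial_df)<\infty.
\end{equation}
Put $W=W(k)$ and $K=W[1/p]$.
We write $\Lambda=W/qW$, where $q=p^n$ and $n\geq1$ is arbitrary.
A subscript $\Lambda$ indicates reduction modulo $q$.

\subsection{}
\label{loc}
We recall two standard facts on local cohomology (cf.\ \cite[\S\S3--4]{Ku}).
Let $z=(z_1,\dots,z_d)$ be a regular sequence in a noetherian local ring, with zero set $Z$, and let $N$ be a finite free module.
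\begin{enumerate}
\item[(a)] We have $\HH^r_Z(N)=0$ for $r\neq d$, and $\HH^d_Z(N)=N[1/z_1\cdots z_d]\big/\sum_jN[1/\prod_{l\neq j}z_l]$.
The class of $\omega/z_1\cdots z_d$ is written $[\omega/z]$.
It vanishes if $\omega\in(z)N$.

\item[(b)] If $z'_j=\sum_l b_{jl}z_l$ $(1\leq j\leq d)$ is another regular sequence with zero set $Z$, then $[\omega/z]=[\det(b)\,\omega/z']$.
\end{enumerate}
Let $\cC$ be a bounded complex of sheaves with finite free terms and additive differentials.
By (a), $\HH^{d+r}_Z(\cC)$ is the $r$-th cohomology of the complex $\HH^d_Z(\cC^\bullet)$.
These descriptions come from the \v Cech complex of the open sets $\{z_j\neq0\}$.
Hence the effect of an additive map of sheaves, or of a pullback under which $z$ stays regular, is computed by applying it to fractions.

For the ring $\Lambda[[y]]$, with $y=(y_1,\dots,y_d)$, we obtain
\[
 E:=\HH^d_o(\Lambda[[y]])=\bigoplus_{\alpha\in\Z_{\geq0}^d}\Lambda\,y^{-\alpha-\mathbf 1},\qquad\mathbf 1=(1,\dots,1).
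\]
Let $\Res\colon E\,\dd y\to\Lambda$ take the coefficient of $y^{-\mathbf 1}\dd y$.
It kills exact forms.
If $R$ is a quotient ring of $\Lambda[[x]]$ of finite length, the $x_j$ are nilpotent in $R$.
Geometric series then give Cauchy's formula in $\HH^d_o(R[[y]])=R\otimes_\Lambda E$:
\begin{equation}
\label{cauchy}
 [1/(y-x)]=\sum_\alpha x^\alpha\otimes y^{-\alpha-\mathbf 1},\qquad
 \Res\,[v(y)\,\dd y/(y-x)]=v(x)\in R\quad(v\in\Lambda[[y]]).
\end{equation}
The next lemma and its proof are classical (cf.\ \cite{SS}).

\begin{lem*}
Let $w=(w_1,\dots,w_d)$ be a regular sequence in $\Lambda[[y]]$ such that $\Lambda[[y]]/(w)$ is free of finite rank $\nu$ over $\Lambda$.
Then $\Res\,[\dd w/w]=\nu$.
\end{lem*}
\begin{proof}
Put $R=\Lambda[[x]]/(w(x))$, and let the power series $e_1,\dots,e_\nu$ represent a basis of $R$.
Write $w_j(y)-w_j(x)=\sum_l b_{jl}\,(y_l-x_l)$ in $\Lambda[[x,y]]$, and $\det(b)=\sum_re_r(x)\beta_r(y)$ in $R[[y]]$.
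By \eqref{cauchy} and (b),
\[
 e_s(x)=\Res\,[\det(b)\,e_s(y)\,\dd y/w(y)]=\sum_re_r(x)\Res\,[\beta_re_s\,\dd y/w].
\]
Hence $\Res\,[\beta_re_r\,\dd y/w]=1$ for each $r$.
Setting $x=y$ shows that $\sum_r\beta_re_r\equiv\det(\partial w_j/\partial y_l)$ modulo $(w)$.
Now sum over $r$.
\end{proof}

\subsection{}
\label{acyc}
For a power series $g$, put $\nabla_g=\dd+\dd g\wedge{}$.
If $g\in S=\Lambda[[z_1,\dots,z_m]]$, the complex $(\Omega^\bullet_S,\nabla_g)$ localizes to a complex of sheaves $\cC_g$ on $\Spec S$.
Because $p$ is nilpotent in $S$, its cohomology is concentrated at the critical points of $g$.

\begin{lem*}
Assume that $(\partial_1g,\dots,\partial_mg)$ has finite colength in $S$.
\begin{enumerate}
\item The complex $\cC_g$ is exact outside $o$.
Consequently, $\HH^r_o(\cC_g)\to\HH^r_Z(\cC_g)$ is bijective for all $r$ and all closed subsets $Z\ni o$.
\item There is an ideal $\mathfrak a\subset S$ of finite colength, stable under all $\partial_j$, with $\mathfrak a\,\Omega_S^m\subset\nabla_g\Omega_S^{m-1}$.
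\end{enumerate}
\end{lem*}
\begin{proof}
The operators $D_j=\partial_j+\partial_j(g)$ commute with each other, and $\nabla_g=\sum\dd z_j\wedge D_j$.
From $[D_j,z_l]=\delta_{jl}$ we get $[D_j^q,z_l]=q\,\delta_{jl}D_j^{q-1}=0$.
As $D_j^q$ is continuous and $\Lambda$-linear, it is multiplication by an element $g_j\in S$.
This remains true on every localization $S[1/s]$, since $D_j$ commutes with $s^q$.
Moreover $\partial_l(g_j)=[D_l,D_j^q]=0$.

Jacobson's formula states that $(\partial+a)^p=\partial^p+a^p+\partial^{p-1}(a)$ for a derivation $\partial$ and an element $a$ of a commutative $\mathbb F_p$-algebra.
Since $\partial_j^p\equiv0$ modulo $p$, it gives $D_j^p\equiv(\partial_jg)^p$, and so $g_j\equiv(\partial_jg)^q$.
Thus $\mathfrak a=(g_1,\dots,g_m)$ has finite colength, and $g_jS\subset D_jS$ proves 2.

If $\iota_j$ is contraction with $\partial_j$, then $D_j=\nabla_g\iota_j+\iota_j\nabla_g$ is a null-homotopic endomorphism of $\cC_g$.
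It is invertible on $\{g_j\neq0\}$, and these open sets cover the complement of $o$.
This proves 1.
\end{proof}

\subsection{}
\label{free}
Choose a lift $F\in W[[x]]$ of $f$ with $F(0)=0$.
Write $\Omega^\bullet=\Omega^\bullet_{W[[x]]}$, and define
\[
 V:=\Omega^d/\nabla_F\Omega^{d-1}.
\]

\begin{lem*}
The $W$-module $V$ is free of finite rank, and the projection $(\Omega^\bullet_\Lambda,\nabla_F)\to V_\Lambda[-d]$ is a quasi-isomorphism.
\end{lem*}
\begin{proof}
Apply Lemma \ref{acyc} with $Z=\Spec\Lambda[[x]]$.
It identifies the $r$-th cohomology of $(\Omega^\bullet_\Lambda,\nabla_F)$ with $\HH^r_o(\cC_F)$, which is zero for $r<d$ by \ref{loc}.
This is the second assertion.

Now take $q=p$.
The vanishing of $\HH^{d-1}(\Omega^\bullet/p,\nabla_F)$ shows that $V$ has no $p$-torsion.
By Lemma \ref{acyc}, $V/pV$ has finite dimension.
So for a suitable map $W^r\to\Omega^d$, its sum with $\nabla_F$ is a map $W^r\oplus\Omega^{d-1}\to\Omega^d$ that is surjective modulo $p$.
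Both sides are $p$-adically complete, so this map is surjective, and $V$ is finitely generated.
\end{proof}

\subsection{}
\label{act}
Let $M^\bullet=e^F\Omega^\bullet\subset\Omega^\bullet_{K[[x]]}$.
Multiplication by $e^F$ identifies $(\Omega^\bullet,\nabla_F)$ with $(M^\bullet,\dd)$, and $V$ with $M^d/\dd M^{d-1}$.

By a \emph{lift} of $\sigma\in G$ we mean a substitution $\phi$ of $W[[x]]$ that reduces to $\sigma$ and for which the $\phi(x_j)$ have no constant term.
Lifts exist, and they are automorphisms because their linear parts are invertible modulo $p$.
They also act on $K[[x]]$ and on differential forms.
As $f$ is invariant, we have $\phi(F)-F=ph$ with $h\in(x)W[[x]]$.
Since $p^r/r!\in\Z_p$,
\begin{equation}
\label{unit}
 u:=e^{\phi(F)-F}=\sum_{r\geq0}\frac{p^r}{r!}\,h^r\ \in\ 1+hW[[x]].
\end{equation}
The convergence here and below is $(x)$-adic, so $p=2$ is not exceptional.
It follows that $\phi$ preserves $M^\bullet$.
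It acts on $V=\Omega^d/\nabla_F\Omega^{d-1}$ by $[\omega]\mapsto[u\,\phi(\omega)]$.

\begin{lem*}
The action of $\phi$ on $V$ depends only on $\sigma$.
Hence $V$ is a $W[G]$-module.
\end{lem*}
\begin{proof}
The lifts of the elements of $G$ form a group acting on $M^\bullet$.
It is therefore enough to show that a lift $\phi$ of $1$ acts trivially on $V$.
Write $\phi(x_j)=x_j+pv_j$ with $v_j\in(x)W[[x]]$.
Let $\omega=a\,\dd x\in M^d$, and let $s$ be a new variable.
The pullback of $\omega$ by $x\mapsto x+sv$ is
\[
 \sum_\alpha\frac{s^{|\alpha|}}{\alpha!}\,v^\alpha\,\partial^\alpha a\cdot\bigwedge_{j=1}^d(\dd x_j+s\,\dd v_j+v_j\,\dd s)=\omega_s+\dd s\wedge\eta_s,
\]
where $\omega_s$ and $\eta_s$ have coefficients in $K[s][[x]]$ and do not involve $\dd s$.
This form is closed, so
\[
 \phi(\omega)-\omega=\omega_p-\omega_0=\dd\int_0^p\eta_s\,\dd s.
\]
We have $\partial^\alpha a\in M^0$.
Thus the contribution of $\alpha$ to $\eta_s$ is a finite sum of terms $s^{r-1}\zeta/\alpha!$ with $r>|\alpha|$ and $\zeta\in(x)^{|\alpha|}M^{d-1}$.
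Such a term integrates to $p^r\zeta/(r\cdot\alpha!)$, and $p^r/(r\cdot\alpha!)\in\Z_p$ because $r\cdot\alpha!$ divides $r!$.
The sum over $\alpha$ therefore converges in $M^{d-1}$, and $\phi(\omega)-\omega\in\dd M^{d-1}$.
\end{proof}

\subsection{}
\label{trace}
We come to the fixed point formula.

\begin{thm*}
For every $\sigma\neq1$, we have $\Tr(\sigma;V)=(-1)^d\,i(\sigma)$.
\end{thm*}

The idea is to regard a form in two sets of variables $x,y$ as the integral kernel of an operator on $V_\Lambda$.
For a kernel with separated variables, the trace of the operator composed with $\sigma$ is the residue of the kernel along the graph of $\phi$.
By Lemma \ref{acyc}, the Cauchy kernel is cohomologous to a sum of kernels of this kind.

\begin{proof}
It suffices to prove the equality in $\Lambda$ for every $q$.
Fix a lift $\phi$ of $\sigma$.
We write $\phi$, and the series $h$ and $u$ of \eqref{unit}, in the variables $y$, and we put $w_j=y_j-\phi(y_j)$.
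Then $w_1,\dots,w_d,p$ is a system of parameters of $W[[y]]$, hence a regular sequence in any order.
So $W[[y]]/(w)$ is $W$-free of rank $i(\sigma)$, and $w$ is a regular sequence in $\Lambda[[y]]$.
Since $ph=\phi(F)-F$ lies in $(w)$, so does $h$.
Thus
\begin{equation}
\label{uone}
 u\equiv1\pmod{(w)}.
\end{equation}

Put $X=\Spec\Lambda[[y]]$ and $Y=\Spec\Lambda[[x,y]]$.
Let $\cC=\cC_g$ on $Y$, where $g=F(x)-F(y)$.
This $g$ satisfies the hypothesis of Lemma \ref{acyc}.
Let $\gamma,\epsilon\colon X\to Y$ be the closed immersions given by $x_j=\phi(y_j)$ and by $x=0$, respectively.
Let $Z$ be one of the three closed subsets
\[
 \Sigma=\{y=0\},\qquad\{o\},\qquad\Delta=\{y=x\}
\]
of $Y$.
In each case $\gamma^{-1}(Z)=\epsilon^{-1}(Z)=\{o\}$.
We define two maps on $\HH^{2d}_Z(\cC)$.

\smallskip
\emph{The residue along the graph.}
Since $\dd u=u\,\dd(\gamma^*g)$, the rule $\omega\mapsto u\,\gamma^*\omega$ is a morphism of complexes $\cC\to\gamma_*\cC_0$, where $\cC_0$ is the untwisted de Rham complex of $X$.
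By \ref{loc}, $\HH^{2d}_o(\cC_0)$ is the quotient of $E\,\dd y$ by the exact forms.
We obtain
\[
 \tau\colon\HH^{2d}_Z(\cC)\to\HH^{2d}_o(\cC_0)\xrightarrow{\ \Res\ }\Lambda.
\]

\emph{The operator of a kernel.}
Let $\mathfrak a\subset\Lambda[[x]]$ be an ideal as in Lemma \ref{acyc} for $F$.
As $\Lambda[[x]]/\mathfrak a$ has finite length, we have morphisms of complexes of sheaves
\[
 \cC\to\cC/\mathfrak a\cC=(\Omega^\bullet_\Lambda/\mathfrak a\Omega^\bullet_\Lambda,\nabla_F)\otimes_\Lambda\epsilon_*\cC_{-F}\to V_\Lambda[-d]\otimes_\Lambda\epsilon_*\cC_{-F}.
\]
By \ref{loc}, $\HH^d_o(\cC_{-F})$ is the module $E^\nabla:=\{\lambda\in E\mid\dd\lambda=\lambda\,\dd F\}$.
For $\lambda\in E^\nabla$ we have $\lambda\nabla_F\eta=\dd(\lambda\eta)$.
Hence $\langle\lambda,[\omega]\rangle:=\Res(\lambda\,\omega(y))$ is a well-defined linear form on $V_\Lambda$.
We obtain
\[
 \rho\colon\HH^{2d}_Z(\cC)\to V_\Lambda\otimes_\Lambda E^\nabla\to\End_\Lambda(V_\Lambda),
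\]
where the second map sends $v\otimes\lambda$ to $\langle\lambda,-\rangle\,v$.

\begin{cl}
For each of the three sets $Z$ and all $\kappa\in\HH^{2d}_Z(\cC)$, we have $\tau(\kappa)=\Tr(\sigma\circ\rho(\kappa);V_\Lambda)$.
\end{cl}

Both $\tau$ and $\rho$ are induced by morphisms of complexes that do not depend on $Z$.
They are therefore compatible with the maps
\[
 \HH^{2d}_\Sigma(\cC)\xleftarrow{\ \sim\ }\HH^{2d}_o(\cC)\xrightarrow{\ \sim\ }\HH^{2d}_\Delta(\cC),
\]
which are bijective by Lemma \ref{acyc}.
So we need only treat $Z=\Sigma$.
Here the variables separate.
Indeed $\HH^d_\Sigma(\Lambda[[x,y]])=\Lambda[[x]]\otimes_\Lambda E$, and thus
\[
 \HH^d_\Sigma(\cC^\bullet)=(\Omega^\bullet_\Lambda,\nabla_F)\otimes_\Lambda\HH^d_o(\cC_{-F}^\bullet).
\]
The second factor is a bounded complex of free $\Lambda$-modules, so Lemma \ref{free} gives $\HH^{2d}_\Sigma(\cC)\cong V_\Lambda\otimes_\Lambda E^\nabla$.
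This group is therefore generated by the classes $\kappa$ of the cocycles $\omega(x)\lambda(y)$, with $\omega\in\Omega^d_\Lambda$ and $\lambda\in E^\nabla$.
For such a class $\rho(\kappa)=\langle\lambda,-\rangle\,[\omega]$, and
\[
 \tau(\kappa)=\Res\bigl(\lambda\,u\,\phi(\omega)\bigr)=\langle\lambda,\sigma[\omega]\rangle=\Tr(\sigma\circ\rho(\kappa);V_\Lambda).
\]
The claim is proved.

\smallskip
We apply it with $Z=\Delta$ to the Cauchy kernel
\[
 \delta=[\dd z/z]\in\HH^d_\Delta(\cC^d),\qquad z=y-x.
\]
This is a cocycle.
Indeed $\dd\delta=0$; and if we write $g=\sum a_jz_j$, then $\dd g\wedge\dd z=\sum z_j\,\dd a_j\wedge\dd z$, so $\dd g\wedge\delta=0$.
Since $\gamma^*z=w$, the congruence \eqref{uone} and Lemma \ref{loc} give
\[
 \tau(\delta)=\Res\,[u\,\dd w/w]=\Res\,[\dd w/w]=i(\sigma).
\]
The component of $\dd z$ of degree $d$ in the $\dd x_j$ is $(-1)^d\dd x$.
By \eqref{cauchy} with $R=\Lambda[[x]]/\mathfrak a$, the image of $\delta$ in $V_\Lambda\otimes E^\nabla\subset V_\Lambda\otimes E$ is $(-1)^d\sum_\alpha[x^\alpha\dd x]\otimes y^{-\alpha-\mathbf 1}$, and $\rho(\delta)=(-1)^d\,\mathrm{id}$.
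The claim now reads $i(\sigma)=(-1)^d\Tr(\sigma;V_\Lambda)$.
\end{proof}

\section{$\Q_\ell$-rationality of the representation}
\label{sec2}
What remains is character theory.
We argue as Serre does for discrete valuation rings in \cite[\S19.2]{Slin}.

\subsection{}
\label{facts}
For a field $L$ of characteristic $0$, let $\mathrm R_L(G)$ be the group generated by the characters of representations of $G$ over $L$.
We use two facts, valid for every finite group.
\begin{enumerate}
\item[(a)] A representation over $\overline L$ whose character lies in $\mathrm R_L(G)$ can be realized over $L$ \cite[\S12.1, Prop.~33]{Slin}.

\item[(b)] Suppose that a virtual character over a finite extension of $\Q_\ell$ takes values in $\Q_\ell$ and vanishes at all elements of order divisible by $\ell$.
Then it is a difference of characters of finite projective $\Z_\ell[G]$-modules, and so it lies in $\mathrm R_{\Q_\ell}(G)$ \cite[\S16.2, Thm.~37]{Slin}.
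\end{enumerate}

\subsection{}
\label{tame}
The following observation makes (b) applicable in any dimension.

\begin{lem*}
If the order of $\sigma$ is divisible by $\ell$, then $i(\sigma)=1$.
\end{lem*}
\begin{proof}
Let $\xi$ be a power of $\sigma$ of order $\ell$.
Then $I_\xi\subset I_\sigma\subset\m$.
As $\ell\neq p$, averaging gives a $\xi$-equivariant $k$-linear section of $\m\to\m/\m^2$.
So $A=k[[x]]$ has coordinates in which $\xi$ acts linearly.
The ideal $I_\xi$ is then generated by linear forms.
Since it has finite colength, it equals $\m$.
\end{proof}

\subsection{Proof of the main theorem}\label{pf}\mbox{}\\
By \ref{red} we may assume \eqref{hyp}.
By Theorem \ref{trace}, the character $\chi_V$ of $V\otimes_WK$ has integer values.
It is the character of a representation over $\overline\Q$, because $K$ has characteristic $0$.
Put $\theta=(-1)^d\chi_V$.
Then
\begin{equation}
\label{formula}
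 a_G=\langle\theta,1\rangle\,r_G-\theta,
\end{equation}
since the two sides agree outside $1$ and both have sum zero over $G$.
Hence $a_G$ is a virtual character.
For an irreducible complex character $\chi$, the integer
\[
 \langle a_G,\chi\rangle=\frac1{|G|}\sum_{\sigma\neq1}i(\sigma)\bigl(\chi(1)-\overline{\chi(\sigma)}\bigr)
\]
is nonnegative, because each term has nonnegative real part.
So $a_G$ is the character of a representation over $\overline\Q$, which proves part 1.

By Lemma \ref{tame}, the integer-valued virtual character $a_G-r_G+1$ vanishes at the elements of order divisible by $\ell$.
By \ref{facts}\,(b) it lies in $\mathrm R_{\Q_\ell}(G)$, and then so does $a_G$.
Part 2 follows from \ref{facts}\,(a).
\qed

\section{Concluding remarks}

\subsection{}
\label{padic}
Abe conjectured in \cite[\S3.2]{Abe} that the Artin representation can be realized over $W(k)[1/p]$ when the residue field $k$ is perfect.
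For $d=1$ this is a theorem of Fontaine \cite{Fo}.
In equal characteristic, it follows from \S\ref{sec1} once we control the extension of $k$ made in \ref{red}.

\begin{cor*}
If $A$ has characteristic $p$ and perfect residue field $k$, then $a_G$ is the character of a representation over $K=W(k)[1/p]$.
\end{cor*}
\begin{proof}
Let $f=\sum c_rf_r$ be as in Lemma \ref{red}.
For some $N$, each monomial of degree $N$ is congruent modulo $(x)^{N+1}$ to a combination of the $\partial_jf$ with coefficients in $k(c)[x]$.
Let $B\in k[c]\setminus\{0\}$ be a common denominator of these coefficients.
By Nakayama's lemma, specializing $c$ to a point where $B\neq0$ gives an invariant series whose partial derivatives generate an ideal of finite colength.

If $k$ is infinite, there is such a point over $k$.
Then \eqref{hyp} holds without enlarging $k$, and $a_G\in\mathrm R_K(G)$ by \eqref{formula}.
If $k$ is finite, there is such a point over the extension $k_e$ of degree $e$ for every large $e$.
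Restriction of scalars from $W(k_e)[1/p]$ to $K$ gives $e\,a_G\in\mathrm R_K(G)$.
Taking two consecutive values of $e$, we again get $a_G\in\mathrm R_K(G)$.
We conclude by \ref{facts}\,(a).
\end{proof}

\subsection{}
Let $A=k[[x]]$ with $d=1$ and $k$ perfect, and take for $f$ a uniformizer of $A^G$.
The operator $D=\partial+f'$ on $A$ satisfies $D^p=(f')^p$.
So $D$ is injective, and its cokernel $V/pV$ has dimension $\dim_kA/(f')$.
This is the exponent of the different of $A/A^G$, which equals $a_G(1)$ by Hilbert's formula.
Thus $V$ itself has character $a_G$.
The classical Artin representation of a totally ramified Galois extension of $k((f))$ is therefore realized on the cokernel of $\partial+F'$ acting on $W[[x]]$.

\subsection{}
Abe's argument also proves the conjecture \cite[Conj.~5.1]{KSS} on traces on $\ell$-adic vanishing cycles in the geometric case.
We bypass that statement and do not reprove it.
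Our construction starts from a smooth lift of $A$ over $W$, so it says nothing about rings of mixed characteristic.

\end{document}
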